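\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bu}{\bar u}
\newcommand{\bS}{\bar S}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\numberwithin{equation}{section}

\title[Unstable manifolds in the inviscid limit]
{On the unstable manifolds of two-dimensional flows in the inviscid limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Navier--Stokes equations on the two-dimensional torus near a smooth, possibly time-dependent flow whose inviscid linearization has an unstable exponential dichotomy. We prove that the unstable set has a size independent of the viscosity $\nu$ and that its inviscid limits lie in the unstable set of the Euler equations. Nonlinear instability in the energy norm holds uniformly in $\nu$. No relation between the growth rate and the Lyapunov exponent of the particle trajectories is required. When the growth rate exceeds half of this exponent, the unstable sets are Lipschitz manifolds and converge at the rate $\sqrt\nu$.
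\end{abstract}

\maketitle

\section{Introduction}

On a flat torus $\TT^2$, the velocity of an incompressible fluid with viscosity $\nu\geq0$ solves
\begin{equation}\label{NS}
\left\lbrace
\begin{array}{l}
\partial_t u+u\cdot\nabla u-\nu\Delta u+\nabla\pi=F_\nu,\\
\diver u=0.
\end{array}
\right.
\end{equation}
We fix a smooth divergence free vector field $\bu$ on $\RR\times\TT^2$, bounded together with all its space derivatives. We take $F_\nu=\partial_t\bu+\bu\cdot\nabla\bu-\nu\Delta\bu$, so that $\bu$ is a solution for every $\nu$. For a steady Euler flow this force is $-\nu\Delta\bu$ up to a gradient. Write $u=\bu+Kw$, where $w$ has zero mean and $K=\nabla^\perp\Delta^{-1}$ is the Biot--Savart operator, and put $\bar\omega=\curl\bu$. Then \eqref{NS} becomes
\begin{equation}\label{P}
\partial_t w+(\bu+Kw)\cdot\nabla w-\nu\Delta w=Aw,\qquad Aw:=-Kw\cdot\nabla\bar\omega .
\end{equation}

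For fixed $\nu>0$ the dynamics near a steady or time-periodic flow is well understood. Linear instability implies nonlinear instability, and there is a smooth local unstable manifold, see \cite{Yu,He,FPS}. These results use parabolic smoothing to recover the derivative lost in $Kw\cdot\nabla w$, and the neighbourhood in which they apply shrinks with $\nu$. Li \cite{Li} posed the problem of the zero-viscosity limit of these manifolds. Under an assumption on the viscous spectrum he obtained unstable manifolds of size $\sqrt\nu$, which gives no information in the limit. On the linear side, the unstable eigenvalues of steady flows are known to converge as $\nu\to0$, by the work of Shvydkoy and Friedlander \cite{SF}.

For $\nu=0$ an important role is played by the Lyapunov exponent of the particle trajectories. If $\bar X(t,s,x)$ is the flow of $\bu$, it is defined by
$$
\mu=\lim_{t\to+\infty}\frac1t\log\,\sup_{s,x}|D\bar X(s+t,s,x)|\geq0 .
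$$
It vanishes for shear flows, and it is positive when a steady flow has a hyperbolic stagnation point. In the latter case the essential spectrum of the linearized vorticity equation in $H^m$ fills the strip $|\mathrm{Re}\,z|\leq m\mu$, see \cite{SL}, and it may swallow all the unstable eigenvalues. Nonlinear instability of steady Euler flows was first proved under restrictions on the flow or on the growth rate \cite{FSV,Gr,BGS,VF}. The method of Grenier \cite{Gr} also applies to slightly viscous shear flows. Lin \cite{Lin} removed the restrictions for steady planar Euler flows, using the fact that their Lyapunov exponent vanishes in an averaged sense. This property fails for time-dependent flows with chaotic trajectories. Unstable manifolds of steady Euler flows were constructed by Lin and Zeng \cite{LZ} when the spectral gap exceeds a sufficiently large multiple of $\mu$. A condition of the same kind is needed in the recent extension \cite{LWZ} to stratified fluids. These constructions rewrite the Euler equations as an ordinary differential equation in Lagrangian variables, a structure which viscosity destroys. We also mention \cite{SZ} for other quasilinear equations.

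\

In this paper we solve Li's problem for the unstable sets of two-dimensional flows, without assuming that $\bu$ is steady. Our only hypothesis concerns the linearized \emph{inviscid} equation
\begin{equation}\label{L}
\partial_t w+\bu\cdot\nabla w=Aw,
\end{equation}
whose propagator on mean zero functions of $L^2$ is denoted by $L(t,s)$, $t,s\in\RR$.

\medskip
\noindent{\bf (H)} {\it There are numbers $0<\alpha<\beta$ and $C_0$, and nonzero projections $P(t)$ with $P(t)L(t,s)=L(t,s)P(s)$, such that, with $Q=I-P$,}
$$
\|L(t,s)Q(s)\|_{L^2\to L^2}\leq C_0e^{\alpha(t-s)}\quad(t\geq s),
$$
$$
\|L(t,s)P(s)\|_{L^2\to L^2}\leq C_0e^{\beta(t-s)}\quad(t\leq s).
$$

For steady or time-periodic flows, (H) holds as soon as there is one unstable eigenvalue or Floquet multiplier, see Proposition \ref{floquet}. We fix once and for all
$$
\rho\in(\alpha,\beta)\qquad\hbox{and}\qquad a\in(0,1)\quad\hbox{with}\quad a\mu<\rho .
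$$
Let $B$ be the Besov space $B^0_{\infty,1}$, whose definition is recalled in the next section. The \emph{unstable set} $\cW_\nu(\delta)$ is the set of solutions of \eqref{P} on $(-\infty,0]$ such that
$$
\|w(t)\|_B\leq\delta e^{\rho t}\quad\hbox{for all } t\leq0 .
$$
When $\nu>0$ and $\bu$ is steady or periodic, these are backward orbits on the classical strong unstable manifold. We put $E=P(0)L^2$.

\begin{theo}\label{thm1}
Assume {\rm(H)}. Then $E$ is a finite dimensional subspace of $C^a$. For every $\kappa\in(0,\frac12]$ there are $\delta_0>0$ and $C$ such that the following holds for all $0\leq\nu\leq\delta_0$ and $0<\delta\leq\delta_0$.
\begin{itemize}
\item[i)] For every $\xi\in E$ with $\|\xi\|_B\leq\delta/C$ there is $w\in\cW_\nu(\delta)$ with $P(0)w(0)=\xi$.
\item[ii)] Every $w\in\cW_\nu(\delta)$ satisfies, with $\xi=P(0)w(0)$,
$$
\|w(0)-\xi\|_B\leq\kappa\|\xi\|_B,\qquad \|\xi\|_B\leq C\|Kw(0)\|_{L^2},
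$$
$$
\|w(t)\|_{C^a}\leq Ce^{\rho t}\|\xi\|_B\quad\hbox{for all } t\leq 0.
$$
\item[iii)] If $\nu_k\to0$ and $w_k\in\cW_{\nu_k}(\delta)$, then a subsequence of $(w_k)$ converges in $L^\infty((-\infty,0];B)$ to an element of $\cW_0(\delta)$.
\end{itemize}
\end{theo}

Under an explicit gap condition the unstable set is a graph over $E$, and the whole graph converges.

\begin{theo}\label{thm2}
Assume {\rm(H)} and $\mu<2\rho$, and choose $a>\frac12$. If $\delta_0$ is small enough, the solution in Theorem {\rm\ref{thm1} i)} is unique. Denoting it by $w^\xi_\nu$, we have for $t\leq0$
\begin{align*}
\|w^\xi_\nu(t)-w^{\xi'}_\nu(t)\|_{H^{-a}}&\leq Ce^{\rho t}\|\xi-\xi'\|_B,\\
\|w^\xi_\nu(t)-w^{\xi}_0(t)\|_{H^{-a}}&\leq C\sqrt\nu\,e^{\rho t}\|\xi\|_B .
\end{align*}
Moreover, for every integer $k\geq1$ with $k\mu<\rho$, we have $\|w^\xi_\nu(t)\|_{H^k}\leq C_ke^{\rho t}\|\xi\|_B$ with $C_k$ independent of $\nu$.
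\end{theo}

The last result is nonlinear instability, uniformly in the viscosity. It again needs no condition on $\mu$.

\begin{theo}\label{thm3}
Assume {\rm(H)} and let $f\in B$ with $P(0)f\neq0$. There are $c>0$ and $C$ with the following property. Let $0<\varepsilon\leq c$ and $0\leq\nu\leq c$, and let $g$ be a smooth mean zero function with $\sup_t\|g(t)\|_B\leq c\,\varepsilon$. Then the solution of
\begin{equation}\label{Pg}
\partial_t w+(\bu+Kw)\cdot\nabla w-\nu\Delta w=Aw+g
\end{equation}
with $w(0)=\varepsilon f$ satisfies $\|Kw(t_*)\|_{L^2}\geq c$ at some time $t_*\leq\rho^{-1}|\log\varepsilon|+C$.
\end{theo}

\begin{rema}
In Theorem \ref{thm3} one may take for $f$ a trigonometric polynomial, so that the initial perturbation is small in every Sobolev norm. If $\bu$ solves the unforced Euler equations, the choice $g=\nu\Delta\bar\omega$ gives the unforced Navier--Stokes equations, and the theorem applies when $\nu/\varepsilon$ is small. For $\nu=0$ and steady $\bu$, instability in the energy norm is due to Lin \cite{Lin}. To our knowledge it is new for time-dependent flows, and so is the uniformity in $\nu$ without a condition on $\mu$.
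\end{rema}

\begin{rema}
For an unstable shear flow, such as the main example $\bar\omega=\cos x_2$ of \cite{Li}, we have $\mu=0$. By Theorem \ref{thm2} and interpolation, the viscous unstable manifolds then converge to the inviscid one in every $H^k$, over a fixed ball of $E$. Theorems \ref{thm1} and \ref{thm3} also cover all unstable cellular flows, see \cite{CCDV} for examples.
\end{rema}

\begin{rema}
When $\mu\geq2\rho$ we do not prove that $w$ is determined by $\xi$, nor that every element of $\cW_0(\delta)$ is a limit of viscous solutions. The threshold comes from the product $w\,Kz$, where $z$ is the difference of two solutions. We do not know whether it is optimal. Stable and center manifolds are not considered here.
\end{rema}

Let us describe the proof. The nonlinear viscous flow is not close to $L(t,s)$ in operator norm on any space of bounded vorticities, because a small change of the drift or a small viscosity alters the high frequencies completely. We therefore do not try to make the error small. We show that over a time $T$, for small enough data and viscosity, it is at most linear in $T$ when measured in $B$. This is negligible compared with the factor $e^{\beta T}$ provided by (H). The space $B$ is suited to this purpose for two reasons. It controls the Lipschitz norm of the velocity, and transport-diffusion equations grow only linearly in it, as discovered by Vishik \cite{Vi} for $\nu=0$ and by Hmidi and Keraani \cite{HK} for $\nu>0$. The remaining part of the error is produced by the smoothing operator $A$, and it is small by interpolation, in the spirit of the bootstrap of \cite{BGS}. We conclude with discrete versions of the classical cone and Lyapunov--Perron arguments, in which compactness replaces contraction.

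\

Section 2 contains the notation and the transport estimates. In Section 3 we transfer the dichotomy (H) to the spaces that we use. The three theorems are proved in Section 4. Two of the transport estimates are proved in the appendix.

\section{Notations and preliminaries}

All vorticities are real and have zero mean. We set $\|f\|_{H^\sigma}=\|(-\Delta)^{\sigma/2}f\|_{L^2}$, so that $\|f\|_{H^{-1}}=\|Kf\|_{L^2}$. Constants $C$ may depend on $\bu$, on the torus, on $\rho$, $a$ and on the constants in (H). Constants $C_T$ may also depend on the length $T$ of a time interval. None of them depends on $\nu$, on $\delta$ or on the initial time. We fix $\mu'>\mu$ with $a\mu'<\rho$. Since (H) remains true when $\alpha$ is increased, we may assume that
\begin{equation}\label{order}
a\mu'<\alpha<\rho<\beta .
\end{equation}

\

$\bullet$ Let $(\Delta_q)_{q\geq-1}$ be the nonhomogeneous Littlewood--Paley blocks, see \cite{BCD}. The norm of $B$ is
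$$
\|f\|_B=\sum_{q\geq-1}\|\Delta_qf\|_{L^\infty}.
$$
We have $C^a\subset B\subset L^\infty$, the first embedding being compact, and $\|Kf\|_{W^{1,\infty}}\leq C\|f\|_B$. The norm of $B$ is lower semicontinuous for the convergence of distributions. By Bernstein's inequality, $\|\Delta_qf\|_{L^\infty}$ is bounded both by $C2^{2q}\|f\|_{H^{-1}}$ and by $C2^{-aq}\|f\|_{C^a}$. This gives the first of the interpolation inequalities
\begin{equation}\label{interp}
\|f\|_B\leq C\|f\|_{C^a}^{\frac{2}{2+a}}\|f\|_{H^{-1}}^{\frac{a}{2+a}},\qquad
\|f\|_{H^{-a}}\leq\|f\|_{L^2}^{1-a}\|f\|_{H^{-1}}^{a}.
\end{equation}

\

$\bullet$ The operator $A=A(t)$ gains one derivative. With $p=2/(1-a)$, Sobolev embeddings show that it is bounded, uniformly in $t$, between the following spaces:
\begin{equation}\label{A}
A:H^{-1}\to L^2,\qquad A:L^2\to H^1\subset L^p,\qquad A:L^p\to W^{1,p}\subset C^a .
\end{equation}

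\

$\bullet$ Let $b$ be a divergence free vector field, Lipschitz in space locally uniformly in time, and let $\nu\geq0$. We denote by $S(t,s)$, $t\geq s$, the propagator of
$$
\partial_tf+b\cdot\nabla f-\nu\Delta f=0 .
$$
It is a contraction on every Lebesgue space. We write $\bS(t,s)$ when $b=\bu$ and $\nu=0$. Duhamel integrals are understood in the sense of distributions. By regularization, it is enough to prove the estimates below for smooth $b$ and smooth data.

The next estimate is due to Vishik \cite{Vi} and Hmidi--Keraani \cite{HK}. We include a proof, based on the splitting of the initial datum used in \cite{HK,AHK}.

\begin{prop}\label{log}
Let $V=\int_s^t\|\nabla b(\tau)\|_{L^\infty}d\tau$. Uniformly in $\nu\geq0$, we have
$$
\|S(t,s)f\|_{H^{\pm1}}\leq e^V\|f\|_{H^{\pm1}}\qquad\hbox{and}\qquad\|S(t,s)f\|_B\leq C(1+V)\|f\|_B .
$$
\end{prop}

\begin{proof}
Write $S=S(t,s)$ and let $r\in\{2,\infty\}$. Differentiating the equation gives $\|\nabla Sf\|_{L^r}\leq e^V\|\nabla f\|_{L^r}$. Next, suppose that $f=\diver Z(s)$ and let $Z$ solve
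$$
\partial_tZ+b\cdot\nabla Z-\nu\Delta Z=Z\cdot\nabla b .
$$
Since $\diver b=0$, taking the divergence shows that $Sf=\diver Z(t)$. Moreover $\|Z(t)\|_{L^r}\leq e^V\|Z(s)\|_{L^r}$. The case $r=2$ gives the bounds in $H^{\pm1}$.

Now take $r=\infty$. For $q\geq0$ we have $\Delta_qf=\diver Z_q$ with $\|Z_q\|_{L^\infty}\leq C2^{-q}\|\Delta_qf\|_{L^\infty}$. We use the gradient bound for $j>q$, the divergence form for $j<q$, and the maximum principle for all $j$. This yields
$$
\|\Delta_jS\Delta_qf\|_{L^\infty}\leq C\min\big(1,2^{-|j-q|}e^V\big)\|\Delta_qf\|_{L^\infty}.
$$
The sum over $j$ of the minimum is at most $C(1+V)$. It remains to sum over $q$.
\end{proof}

In the following two statements, proved in the appendix, the drift is $b=\bu+v$.

\begin{prop}\label{rate}
There is $\delta_1\in(0,1]$ such that, if $\nu\leq\delta_1$ and $\|v\|_{W^{1,\infty}}\leq\delta_1$ on $[s,t]$, then
$$
\|S(t,s)\|_{C^a\to C^a}+\|S(t,s)\|_{H^{-a}\to H^{-a}}\leq Ce^{a\mu'(t-s)} .
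$$
\end{prop}

\begin{prop}\label{close}
Let $\nu\leq\delta\leq1$, $\|v\|_{W^{1,\infty}}\leq\delta$ on $[s,t]$, $t-s\leq T$ and $\sigma\in[0,1]$. Then
\begin{equation}\label{visc}
\Big\|\int_s^tS(t,\tau)\,\nu\Delta h(\tau)\,d\tau\Big\|_{H^{-\sigma}}\leq C_T\sqrt\nu\,\|h\|_{L^2([s,t];H^{1-\sigma})}
\end{equation}
and
\begin{equation}\label{weak}
\|(S-\bS)(t,s)f\|_{H^{-1}}\leq C_T\,\delta^{\frac{1-\sigma}2}\|f\|_{H^{-\sigma}} .
\end{equation}
\end{prop}

\section{Properties of the linearized equation}

The propagator of \eqref{L} satisfies the two Duhamel formulas
\begin{align}
L(t,s)&=\bS(t,s)+\int_s^t\bS(t,\tau)A(\tau)L(\tau,s)\,d\tau,\label{D1}\\
L(t,s)&=\bS(t,s)+\int_s^tL(t,\tau)A(\tau)\bS(\tau,s)\,d\tau.\label{D2}
\end{align}
We first check that (H) is the usual notion of linear instability.

\begin{prop}\label{floquet}
Let $\bu$ be $T_0$-periodic in time, and suppose that $L(T_0,0)$ has spectral radius $e^{\lambda T_0}>1$ on $L^2$. Then {\rm(H)} holds, with $\alpha$ and $\beta$ as close to $\lambda$ as we wish.
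\end{prop}

\begin{proof}
By \eqref{D1} and \eqref{A}, $M=L(T_0,0)$ is the sum of a unitary operator and of an operator bounded from $L^2$ to $H^1$, hence compact. Its spectrum in $\{|z|>1\}$ therefore consists of isolated eigenvalues of finite multiplicity. Choose $0<\alpha<\beta<\lambda$ such that the annulus $e^{\alpha T_0}\leq|z|\leq e^{\beta T_0}$ contains none of them. Let $P(0)$ be the Riesz projection associated with the eigenvalues outside the annulus, and put $P(t)=L(t,0)P(0)L(0,t)$. This family is real and periodic, and the bounds in (H) follow from the spectral radius formula.
\end{proof}

The proof shows that one may retain all the eigenvalues above any positive growth rate, however small. We now transfer the dichotomy to the spaces $B$ and $H^{-a}$.

\begin{prop}\label{dicho}
Assume {\rm(H)}. Then
\begin{equation}\label{Preg}
\|P(s)f\|_{C^a}\leq C\|f\|_{H^{-a}} .
\end{equation}
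In particular $P(s)$ has finite rank. Moreover, for $Y=B$ and for $Y=H^{-a}$,
$$
\|L(t,s)Q(s)\|_{Y\to Y}\leq Ce^{\alpha(t-s)}\quad(t\geq s),
$$
$$
\|L(t,s)P(s)\|_{Y\to Y}\leq Ce^{\beta(t-s)}\quad(t\leq s).
$$
\end{prop}

\begin{proof}
Let $f\in L^2$ and $w(t)=L(t,s)P(s)f$ for $t\leq s$. Since $w$ decays in $L^2$ as $t\to-\infty$, we have
$$
w(t)=\int_{-\infty}^t\bS(t,\tau)Aw(\tau)\,d\tau .
$$
By (H) and \eqref{A}, this first gives $\|w(t)\|_{L^p}\leq Ce^{\beta(t-s)}\|P(s)f\|_{L^2}$. Using the formula again, together with Proposition \ref{rate} and $a\mu'<\beta$, we get
\begin{equation}\label{back}
\|L(t,s)P(s)f\|_{C^a}\leq Ce^{\beta(t-s)}\|P(s)f\|_{L^2}.
\end{equation}
Next we apply $L(s,t)P(t)$ to \eqref{D2} and let $t\to+\infty$. The first term on the right tends to zero by (H), and we find
$$
P(s)f=\int_s^{+\infty}L(s,\tau)P(\tau)A(\tau)\bS(\tau,s)f\,d\tau .
$$
Hence
$$
\|P(s)f\|_{L^2}\leq C\int_s^{+\infty}e^{-(\beta-a\mu')(\tau-s)}d\tau\,\|f\|_{H^{-a}}\leq C\|f\|_{H^{-a}} .
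$$
Together with \eqref{back}, this proves \eqref{Preg} and the backward bounds. The projection $P(s)$ is compact on $L^2$, so its rank is finite.

For the forward bound in $B$, let $f\in B$ and $w(t)=L(t,s)Q(s)f$. We have $\|Q(s)f\|_B\leq C\|f\|_B$ by \eqref{Preg}. From (H), \eqref{D1} and \eqref{A} we obtain $\|w(t)\|_{L^p}\leq Ce^{\alpha(t-s)}\|f\|_B$. Proposition \ref{log} and $\alpha>0$ then give
\begin{align*}
\|w(t)\|_B&\leq C(1+t-s)\|f\|_B+C\int_s^t(1+t-\tau)\|w(\tau)\|_{L^p}\,d\tau\\
&\leq Ce^{\alpha(t-s)}\|f\|_B .
\end{align*}
Finally, applying $Q(t)$ to \eqref{D2} yields
$$
L(t,s)Q(s)=Q(t)\bS(t,s)+\int_s^tL(t,\tau)Q(\tau)A(\tau)\bS(\tau,s)\,d\tau .
$$
The norm of the right-hand side on $H^{-a}$ is at most
$$
Ce^{a\mu'(t-s)}+C\int_s^te^{\alpha(t-\tau)}e^{a\mu'(\tau-s)}d\tau,
$$
which is bounded by $Ce^{\alpha(t-s)}$ in view of \eqref{order}.
\end{proof}

We shall use the following consequence. If $\|Q(s)f\|_B\leq\|P(s)f\|_B$, then \eqref{Preg} and \eqref{interp} give $\|P(s)f\|_B\leq C\|P(s)f\|_B^{1-a}\|f\|_{H^{-1}}^a$. Therefore
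\begin{equation}\label{energy}
\|f\|_B\leq2\|P(s)f\|_B\leq C\|Kf\|_{L^2}.
\end{equation}

\section{Proof of the main results}

\subsection{Some a priori estimates}
By a solution of \eqref{Pg} we mean a distributional solution which is continuous in time with values in $L^2$ and locally bounded with values in $B$. The following statement is essentially contained in \cite{Vi,HK}.

\begin{prop}\label{wp}
Let $f\in B$, $\nu\in[0,1]$, and let $g$ be smooth with zero mean. Then \eqref{Pg} has a unique solution on $[s,+\infty)$ with $w(s)=f$. On $[s,s+T]$ it satisfies
\begin{equation}\label{apriori}
\|w(t)\|_B\leq C_T\,m\,e^{C_Tm},\qquad m:=\|f\|_B+\sup_{[s,s+T]}\|g\|_B .
\end{equation}
On bounded subsets of $B$, the map $f\mapsto w(t)$ is Lipschitz for the $H^{-1}$ norm.
\end{prop}

\begin{proof}
The maximum principle and \eqref{A} give $\|w(t)\|_{L^\infty}\leq C_Tm$, and hence $\|Aw+g\|_B\leq C_Tm$. By Proposition \ref{log} with $b=\bu+Kw$,
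$$
\|w(t)\|_B\leq C_T\,m\Big(1+\int_s^t\|w(\tau)\|_B\,d\tau\Big),
$$
and \eqref{apriori} follows from Gronwall's lemma.

If $w_1$ and $w_2$ are solutions with the same $g$ and with viscosities $\nu$ and $\nu'$, then $z=w_1-w_2$ solves
\begin{equation}\label{diff}
\partial_tz+(\bu+Kw_1)\cdot\nabla z-\nu\Delta z=Az-\diver(w_2\,Kz)+(\nu-\nu')\Delta w_2 .
\end{equation}
For $\nu'=\nu$ the right-hand side is bounded in $H^{-1}$ by $C(1+\|w_2\|_{L^\infty})\|z\|_{H^{-1}}$. Proposition \ref{log} and Gronwall's lemma give the Lipschitz bound, and thus uniqueness.

For existence, we approximate $f$ in $B$ by smooth data, for which global smooth solutions are classical. These solutions are bounded in $B$ and converge in $H^{-1}$, locally uniformly in time. The limit solves a transport-diffusion equation with Lipschitz drift and bounded source, so it is continuous in $L^2$.
\end{proof}

\subsection{Comparison with the linearized flow}
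The main step is the following estimate. What matters is that $C_1$ does not depend on $T$.

\begin{prop}\label{key}
Let $Y=B$ or $Y=H^{-a}$. There is a constant $C_1\geq 1$ such that for every $T\geq1$ there is $\delta_T>0$ with the following property. Let $\nu\leq\delta_T$ and $b=\bu+v$, with $\|v\|_{W^{1,\infty}}\leq\delta_T$ on $[s,s+T]$. Let $z$ and $J$ be bounded with values in $Y$ on this interval and satisfy
$$
z(t)=S(t,s)z(s)+\int_s^tS(t,\tau)Az(\tau)\,d\tau+J(t).
$$
Then, with $m=\|z(s)\|_Y$ and $j=\sup_t\|J(t)\|_Y$,
\begin{gather}
\sup_t\|z(t)\|_Y\leq C_T(m+j),\label{rough}\\
\|z(s+T)-L(s+T,s)z(s)\|_Y\leq C_1e^{\alpha T}m+C_T\,j.\label{fine}
\end{gather}
\end{prop}

\begin{proof}
Assume that $\nu$ and $\|v\|_{W^{1,\infty}}$ are at most $\delta\leq\delta_1$. By Proposition \ref{log} if $Y=B$, and by Proposition \ref{rate} if $Y=H^{-a}$, the norms of $S(t,\tau)$ and $\bS(t,\tau)$ on $Y$ are at most $C(1+t-\tau)$ and $Ce^{a\mu'(t-\tau)}$ respectively. In both cases
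\begin{equation}\label{free}
\|S(t,\tau)\|_{Y\to Y}+\|\bS(t,\tau)\|_{Y\to Y}\leq Ce^{\alpha(t-\tau)},
\end{equation}
with $C$ independent of $T$. Put $\bar z(t)=L(t,s)z(s)$. Since $A$ is bounded on $Y$, Gronwall's lemma gives \eqref{rough} and $\|\bar z(t)\|_Y\leq C_Tm$. Subtracting \eqref{D1}, we get
\begin{equation}\label{split}
z(t)-\bar z(t)=(S-\bS)(t,s)z(s)+D(t)+J(t),
\end{equation}
where
$$
D(t)=\int_s^t(S-\bS)(t,\tau)A\bar z(\tau)\,d\tau+\int_s^tS(t,\tau)A(z-\bar z)(\tau)\,d\tau .
$$

We estimate $D$ in a stronger and in a weaker norm. Let $Y^+=C^a$ if $Y=B$, and $Y^+=L^2$ if $Y=H^{-a}$. The operator $A$ maps $Y$ to $Y^+$, and $S$, $\bS$ are bounded on $Y^+$. Thus
$$
\|D(t)\|_{Y^+}\leq C_T(m+j).
$$
Next, put $\delta'=\delta^{(1-a)/2}$. Since $Y\subset H^{-a}$, it follows from \eqref{weak} with $\sigma=a$ that the two terms containing $S-\bS$ are bounded in $H^{-1}$ by $C_T\delta'm$. Therefore
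$$
\|(z-\bar z)(t)\|_{H^{-1}}\leq C_T(\delta'm+j)+C_T\int_s^t\|(z-\bar z)(\tau)\|_{H^{-1}}d\tau .
$$
By Gronwall's lemma $z-\bar z$, and hence $D$, is bounded in $H^{-1}$ by $C_T(\delta'm+j)$.

By \eqref{interp} and Young's inequality we have, for some $\theta\in(0,1)$,
$$
\|D(t)\|_Y\leq C_T(m+j)^{1-\theta}(\delta'm+j)^\theta\leq\tfrac12(m+j)+C_T(\delta'm+j).
$$
If $\delta$ is small enough depending on $T$, the right-hand side is at most $m+C_Tj$. Inserting this and \eqref{free} into \eqref{split} proves \eqref{fine}.
\end{proof}

We now pass to discrete time. For $f\in Y$ put
$$
|f|_t=\max\big(\|P(t)f\|_Y,\|Q(t)f\|_Y\big).
$$
By \eqref{Preg}, $\frac12\|f\|_Y\leq|f|_t\leq C_2\|f\|_Y$ for some constant $C_2$. Given $T$, we write
$$
\Lambda=e^{\rho T},\quad L_n=L((n+1)T,nT),\quad P_n=P(nT),\quad Q_n=Q(nT).
$$
Let $\eta\in(0,\frac14]$. Since $\alpha<\rho<\beta$, Proposition \ref{dicho} allows us to fix $T=T(\eta)\geq1$ such that, for both choices of $Y$ and for all $n$,
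\begin{equation}\label{T}
\|L_nQ_n\|_{Y\to Y}\leq\eta\Lambda,\quad\|L_n^{-1}P_{n+1}\|_{Y\to Y}\leq\frac\eta\Lambda,\quad4C_1C_2e^{\alpha T}\leq\eta\Lambda .
\end{equation}
From now on the constants $C$ may depend on $\eta$. For a sequence $(z_n)$ in $Y$ we use the notation
$$
p_n=\|P_nz_n\|_Y,\quad q_n=\|Q_nz_n\|_Y,\quad m_n=\max(p_n,q_n),\quad R_n=z_{n+1}-L_nz_n,
$$
and we consider, for a number $\gamma\geq0$, the condition
\begin{equation}\label{R}
|R_n|_{(n+1)T}\leq\eta\Lambda m_n+\gamma\Lambda^{n+1}.
\end{equation}

\begin{lemm}\label{step}
There is $\delta_*>0$ such that the following holds. If $w$ solves \eqref{Pg} with
$$
\nu\leq\delta_*,\qquad\|w(nT)\|_B\leq\delta_*,\qquad\sup_t\|g(t)\|_B\leq\delta_*\|w(nT)\|_B,
$$
then $z_n=w(nT)$ and $z_{n+1}=w((n+1)T)$ satisfy \eqref{R} with $Y=B$ and $\gamma=0$.
\end{lemm}

\begin{proof}
By \eqref{apriori}, $\|Kw\|_{W^{1,\infty}}\leq C\delta_*$ on $[nT,(n+1)T]$. For small $\delta_*$ we may thus apply Proposition \ref{key} with $v=Kw$, $z=w$ and $J(t)=\int_{nT}^tS(t,\tau)g(\tau)d\tau$. Since $j\leq C\delta_*\|z_n\|_B$, we get $\|R_n\|_B\leq2C_1e^{\alpha T}\|z_n\|_B$ if $\delta_*$ is small. The last condition in \eqref{T} gives \eqref{R}.
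\end{proof}

\begin{lemm}\label{seq}
Condition \eqref{R} implies
\begin{equation}\label{pq}
q_{n+1}\leq2\eta\Lambda m_n+\gamma\Lambda^{n+1},\qquad p_n\leq\frac\eta\Lambda\,p_{n+1}+\eta^2m_n+\eta\gamma\Lambda^n .
\end{equation}
If \eqref{R} holds for all $n\leq-1$ and $x:=\sup_{n\leq0}\Lambda^{-n}m_n$ is finite, then
$$
x\leq\max(p_0,2\gamma)\qquad\hbox{and}\qquad q_0\leq2\eta x+\gamma .
$$
\end{lemm}

\begin{proof}
We have
$$
Q_{n+1}z_{n+1}=L_nQ_nz_n+Q_{n+1}R_n,\qquad P_nz_n=L_n^{-1}P_{n+1}(z_{n+1}-R_n),
$$
so \eqref{pq} follows from \eqref{T}. If $x$ is finite, \eqref{pq} shows that $\Lambda^{-n}q_n$ for $n\leq0$, and $\Lambda^{-n}p_n$ for $n\leq-1$, are at most $2\eta x+\gamma$. Hence $x\leq\max(p_0,\frac12x+\gamma)$, which gives the claim.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
The assertion on $E$ is contained in Proposition \ref{dicho}. We take $\eta=\kappa/2$, $Y=B$ and $\delta_0\leq\min(\delta_*,\delta_1)$. The number $\delta_0$ will be decreased a finite number of times.

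\

i) Let $\xi\in E$ with $2\|\xi\|_B\leq\delta_*$. Denote by $\Phi_n$ the solution map of \eqref{P} from time $nT$ to time $(n+1)T$, and put $N_n=\Phi_n-L_n$. Consider the set
$$
\mathcal C=\Big\{(f_n)_{n\leq0}\ :\ f_n\in B,\quad|f_n|_{nT}\leq\Lambda^n\|\xi\|_B\Big\},
$$
endowed with the product of the $H^{-a}$ topologies. It is convex. Each factor is bounded in $L^2$, and it is closed by \eqref{Preg} and the lower semicontinuity of the $B$ norm. Hence $\mathcal C$ is compact. Define a map $(f_n)\mapsto(f'_n)$ by
\begin{align*}
Q_nf'_n&=Q_n\Phi_{n-1}(f_{n-1})&&(n\leq0),\\
P_nf'_n&=L_n^{-1}P_{n+1}\big(f_{n+1}-N_n(f_n)\big)&&(n\leq-1),\\
P_0f'_0&=\xi .
\end{align*}
By Lemma \ref{step}, $|N_n(f_n)|_{(n+1)T}\leq\eta\Lambda^{n+1}\|\xi\|_B$. Together with \eqref{T} this gives
$$
\|Q_nf'_n\|_B\leq2\eta\Lambda^n\|\xi\|_B,\qquad\|P_nf'_n\|_B\leq(\eta+\eta^2)\Lambda^n\|\xi\|_B\quad(n\leq-1),
$$
so $\mathcal C$ is mapped into itself. On bounded subsets of $L^2$ the topologies of $H^{-1}$ and $H^{-a}$ coincide. Propositions \ref{wp} and \ref{dicho} then show that the map is continuous.

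By the Schauder--Tychonoff theorem there is a fixed point. It satisfies $P_0f_0=\xi$ and $f_{n+1}=\Phi_n(f_n)$ for all $n\leq-1$, and therefore defines a solution $w$ of \eqref{P} on $(-\infty,0]$. By \eqref{apriori}, $\|w(t)\|_B\leq Ce^{\rho t}\|\xi\|_B$. Thus $w\in\cW_\nu(\delta)$ if $\|\xi\|_B\leq\delta/C$.

\

ii) Let $w\in\cW_\nu(\delta)$. Lemmas \ref{step} and \ref{seq} apply to $z_n=w(nT)$ with $\gamma=0$. They give $m_n\leq\Lambda^n\|\xi\|_B$ and
$$
\|w(0)-\xi\|_B=q_0\leq\kappa\|\xi\|_B .
$$
The bound $\|\xi\|_B\leq C\|Kw(0)\|_{L^2}$ then follows from \eqref{energy}. By \eqref{apriori} we also have $\|w(t)\|_B\leq Ce^{\rho t}\|\xi\|_B$. Let $S$ be the propagator with drift $\bu+Kw$. Letting the initial time tend to $-\infty$ in Duhamel's formula, we find
$$
w(t)=\int_{-\infty}^tS(t,\tau)Aw(\tau)\,d\tau .
$$
For small $\delta_0$, Proposition \ref{rate} applies on the whole half-line. Since $a\mu'<\rho$, we get
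$$
\|w(t)\|_{C^a}\leq C\int_{-\infty}^te^{a\mu'(t-\tau)}e^{\rho\tau}d\tau\,\|\xi\|_B\leq Ce^{\rho t}\|\xi\|_B .
$$

\

iii) By ii), $\|w_k(t)\|_{C^a}\leq C\delta e^{\rho t}$, and by the equation $\partial_tw_k$ is bounded in $H^{-2}$. Since $C^a$ is compactly embedded in $B$, Ascoli's theorem gives a subsequence which converges in $B$ locally uniformly in time. The uniform decay at $-\infty$ makes the convergence uniform. The limit solves \eqref{P} with $\nu=0$ and satisfies the bound that defines $\cW_0(\delta)$. \qed

\subsection{Proof of Theorem \ref{thm2}}
Let $w_1\in\cW_\nu(\delta)$ and $w_2\in\cW_{\nu'}(\delta)$, where $\nu'=\nu$ or $\nu'=0$. Put $\xi_i=P(0)w_i(0)$, $z=w_1-w_2$ and $z_n=z(nT)$. We work in $Y=H^{-a}$. By \eqref{diff}, Proposition \ref{key} applies on $[nT,(n+1)T]$ with $v=Kw_1$ and
$$
J(t)=\int_{nT}^tS(t,\tau)\big(-\diver(w_2\,Kz)+(\nu-\nu')\Delta w_2\big)(\tau)\,d\tau .
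$$
Since $1-a<a$, multiplication by a $C^a$ function is bounded on $H^{1-a}$, and $C^a\subset H^{1-a}$. Theorem \ref{thm1} ii) thus gives
$$
\|\diver(w_2\,Kz)\|_{H^{-a}}\leq C\delta\|z\|_{H^{-a}},\qquad\|w_2(t)\|_{H^{1-a}}\leq Ce^{\rho t}\|\xi_2\|_B .
$$
Using \eqref{visc} with $\sigma=a$ and then \eqref{rough}, we obtain
$$
j\leq C\delta\big(\|z_n\|_{H^{-a}}+j\big)+C\sqrt{\nu-\nu'}\,\Lambda^n\|\xi_2\|_B .
$$
For small $\delta_0$ the term $C\delta j$ is absorbed, and \eqref{fine} becomes
$$
\|R_n\|_{H^{-a}}\leq2C_1e^{\alpha T}\|z_n\|_{H^{-a}}+C\sqrt{\nu-\nu'}\,\Lambda^n\|\xi_2\|_B .
$$
Hence \eqref{R} holds for all $n\leq-1$, with $\gamma=C\sqrt{\nu-\nu'}\,\|\xi_2\|_B$. The sequence $\Lambda^{-n}m_n$ is bounded by the definition of the unstable sets. Lemma \ref{seq}, combined with \eqref{rough} for the intermediate times, yields
$$
\|w_1(t)-w_2(t)\|_{H^{-a}}\leq Ce^{\rho t}\Big(\|\xi_1-\xi_2\|_B+\sqrt{\nu-\nu'}\,\|\xi_2\|_B\Big).
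$$
This proves uniqueness and the first two estimates.

\

It remains to bound $w=w^\xi_\nu$ in $H^k$ when $k\mu<\rho$. Suppose first that $\nu>0$, so that $w$ is smooth. By parabolic smoothing on unit time intervals,
\begin{equation}\label{qual}
\|w(t)\|_{H^k}\leq C_{k,\nu}\,e^{\rho t}.
\end{equation}
We have to remove the dependence on $\nu$. Choose $\lambda>\mu$ and $\rho'$ with $k\lambda<\rho'<\rho$, and let $G$ be the matrix field given by Lemma \ref{metric} for this $\lambda$. The tensor $\Theta=\nabla^kw$ solves
$$
\partial_t\Theta+(\bu+Kw)\cdot\nabla\Theta-\nu\Delta\Theta=-\sum_{i=1}^k(D\bu^{\,T})_i\,\Theta+\mathcal R,
$$
where $(D\bu^{\,T})_i$ acts on the $i$-th index. The usual tame estimate for the commutator $[\nabla^k,Kw\cdot\nabla]w$ and the smoothness of $\bu$ give
$$
\|\mathcal R\|_{L^2}\leq C_k\|w\|_{H^{k-1}}+C_k\|w\|_B\|w\|_{H^k}.
$$
The energy $\mathcal E=\int\langle G^{\otimes k}\Theta,\Theta\rangle\,dx$ is equivalent to $\|w\|_{H^k}^2$. Applying \eqref{G} to each of the $k$ factors, we find, for some $c_k>0$,
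$$
\mathcal E'+c_k\nu\|w\|_{H^{k+1}}^2\leq\big(2k\lambda+C_k\|w\|_B\big)\mathcal E+C_k\|w\|_{H^{k-1}}\mathcal E^{\frac12}+C_k\nu\|w\|_{H^k}^2 .
$$
We interpolate $H^{k-1}$ between $L^2$ and $H^k$ in the second term, and $H^k$ between $L^2$ and $H^{k+1}$ in the third. This leads to
$$
\mathcal E'\leq\big(2\rho'+C_k\|w\|_B\big)\mathcal E+C_k\|w\|_{L^2}^2 .
$$
Now $\int_{-\infty}^0\|w\|_B\,dt\leq C$ and $\|w(t)\|_{L^2}\leq Ce^{\rho t}\|\xi\|_B$. We apply Gronwall's lemma from a time $s$ and let $s\to-\infty$. The initial term disappears by \eqref{qual}, because $\rho'<\rho$. We get $\mathcal E(t)\leq C_ke^{2\rho t}\|\xi\|_B^2$, uniformly in $\nu$. The case $\nu=0$ follows from the convergence of $w^\xi_\nu$ to $w^\xi_0$. \qed

\subsection{Proof of Theorem \ref{thm3}}
Put
$$
N=\max\Big(1,\frac{\|Q(0)f\|_B}{\|P(0)f\|_B}\Big),\qquad\eta=\frac1{4N},
$$
and let $Y=B$, $z_n=w(nT)$. We choose $c\leq\delta_*$ so small that $c\|f\|_B\leq\delta_*$ and $c\leq\delta_*\|P(0)f\|_B/C_2$. Suppose that for some $n\geq0$
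$$
\|z_n\|_B\leq\delta_*,\qquad q_n\leq Np_n,\qquad p_n\geq\Lambda^np_0 .
$$
This is true for $n=0$. Since $\|z_n\|_B\geq p_0/C_2$ and $p_0=\varepsilon\|P(0)f\|_B$, we have $\sup_t\|g\|_B\leq\delta_*\|z_n\|_B$. Hence Lemma \ref{step} applies. From \eqref{pq} and $m_n\leq Np_n$ we deduce
$$
p_{n+1}\geq\big(4N-\tfrac14\big)\Lambda p_n\geq\Lambda p_n,\qquad q_{n+1}\leq\tfrac12\Lambda p_n\leq p_{n+1}.
$$
By induction there is a first $n\geq1$ such that $\|z_n\|_B>\delta_*$. It satisfies $\Lambda^{n-1}p_0\leq C_2\delta_*$, so that $t_*=nT\leq\rho^{-1}|\log\varepsilon|+C$. Since $q_n\leq p_n$, inequality \eqref{energy} gives $\|Kw(t_*)\|_{L^2}\geq\delta_*/C$. It remains to decrease $c$. \qed

\appendix
\section{Appendix}

We first construct a metric adapted to the flow of $\bu$, by a classical device of hyperbolic dynamics. We write $Db=(\partial_jb_i)_{i,j}$. Recall that a $2\times2$ matrix of determinant one has the same norm as its inverse.

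\begin{lemm}\label{metric}
For every $\lambda>\mu$ there is a smooth field $G(t,x)$ of symmetric matrices, uniformly positive definite and bounded together with all its space derivatives, such that
\begin{equation}\label{G}
(\partial_t+\bu\cdot\nabla)G-D\bu\,G-G\,D\bu^{\,T}\leq2\lambda G .
\end{equation}
\end{lemm}

\begin{proof}
Let $M(\tau,t,x)$ be the inverse transpose of $D\bar X(t+\tau,t,x)$. By the definition of $\mu$ there is $\tau_0>0$ such that $|M(\tau_0,t,x)|\leq e^{\lambda\tau_0}$ for all $(t,x)$. Put
$$
G(t,x)=\int_0^{\tau_0}e^{-2\lambda\tau}\,(M^TM)(\tau,t,x)\,d\tau .
$$
The uniform bounds are clear. Let $x(t)$ be a trajectory of $\bu$, and let $\zeta$ solve $\zeta'=-D\bu^{\,T}(t,x(t))\zeta$. Then $\zeta(t+\tau)=M(\tau,t,x(t))\zeta(t)$, and so
$$
\varphi(t):=\zeta(t)^TG(t,x(t))\zeta(t)=\int_t^{t+\tau_0}e^{-2\lambda(\tau-t)}|\zeta(\tau)|^2d\tau .
$$
Consequently
$$
\varphi'(t)=2\lambda\varphi(t)+e^{-2\lambda\tau_0}|\zeta(t+\tau_0)|^2-|\zeta(t)|^2\leq2\lambda\varphi(t).
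$$
Since $x(t)$ and $\zeta(t)$ are arbitrary at a given time, this is \eqref{G}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rate}]
Take $G$ as above, with $\mu<\lambda<\mu'$. The gradient $\zeta=\nabla S(t,s)f$ solves $(\partial_t+b\cdot\nabla-\nu\Delta)\zeta=-Db^T\zeta$. Hence $\varphi=\zeta^TG\zeta$ satisfies
\begin{align*}
(\partial_t+b\cdot\nabla-\nu\Delta)\varphi={}&\zeta^T\big((\partial_t+b\cdot\nabla-\nu\Delta)G-Db\,G-G\,Db^T\big)\zeta\\
&-4\nu\sum_i\zeta^T\partial_iG\,\partial_i\zeta-2\nu\sum_i\partial_i\zeta^TG\,\partial_i\zeta .
\end{align*}
By \eqref{G} and Young's inequality, the right-hand side is at most
$$
\big(2\lambda+C\|v\|_{W^{1,\infty}}+C\nu\big)\varphi\leq2\mu'\varphi,
$$
provided that $\delta_1$ is small. Using the maximum principle, or integrating over $\TT^2$, we see that the norms of $S(t,s)$ on $W^{1,\infty}$ and on $H^1$ are at most $Ce^{\mu'(t-s)}$.

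After reversing time, the adjoint of $S(t,s)$ is a propagator of the same kind for the base flow $-\bu(-t,x)$, which has the same exponent $\mu$. So the same bound holds on $H^{-1}$, after decreasing $\delta_1$ if necessary. We conclude by interpolation with the contraction property on $L^\infty$ and on $L^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{close}]
Let $\phi(\tau)=S(t,\tau)^*\phi_0$, with $\phi_0$ smooth and of zero mean. The energy estimates for $\phi$ and for $\nabla\phi$ give
$$
\sqrt\nu\,\|\phi\|_{L^2([s,t];H^{1+\sigma})}\leq C_T\|\phi_0\|_{H^\sigma}
$$
for $\sigma=0$ and $\sigma=1$, and hence for all $\sigma\in[0,1]$ by interpolation. The pairing of the integral in \eqref{visc} with $\phi_0$ is $\nu\int_s^t\langle h,\Delta\phi\rangle\,d\tau$. This proves \eqref{visc}.

Now let $h(\tau)=\bS(\tau,s)f$, so that $\|h(\tau)\|_{L^2}=\|f\|_{L^2}$. The difference $y=S(\cdot,s)f-h$ solves
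$$
\partial_ty+b\cdot\nabla y-\nu\Delta y=-\diver(vh)+\nu\Delta h,\qquad y(s)=0 .
$$
By Proposition \ref{log} and \eqref{visc} with $\sigma=1$, we have $\|y(t)\|_{H^{-1}}\leq C_T(\delta+\sqrt\nu)\|f\|_{L^2}$. This is \eqref{weak} for $\sigma=0$. The case $\sigma=1$ follows from Proposition \ref{log}, and the general case by interpolation.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AHK} H. Abidi, T. Hmidi, S. Keraani, \emph{On the global well-posedness for the axisymmetric Euler equations}, Math. Ann. 347 (2010), 15--41.

\bibitem{BCD} H. Bahouri, J.-Y. Chemin, R. Danchin, \emph{Fourier analysis and nonlinear partial differential equations}, Grundlehren Math. Wiss. 343, Springer, 2011.

\bibitem{BGS} C. Bardos, Y. Guo, W. Strauss, \emph{Stable and unstable ideal plane flows}, Chinese Ann. Math. Ser. B 23 (2002), 149--164.

\bibitem{CCDV} G. Cao-Labora, M. Colombo, M. Dolce, P. Ventura, \emph{Instability of two-dimensional Taylor--Green vortices}, arXiv:2601.23040.

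\bibitem{FPS} S. Friedlander, N. Pavlovi\'c, R. Shvydkoy, \emph{Nonlinear instability for the Navier--Stokes equations}, Comm. Math. Phys. 264 (2006), 335--347.

\bibitem{FSV} S. Friedlander, W. Strauss, M. Vishik, \emph{Nonlinear instability in an ideal fluid}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 14 (1997), 187--209.

\bibitem{Gr} E. Grenier, \emph{On the nonlinear instability of Euler and Prandtl equations}, Comm. Pure Appl. Math. 53 (2000), 1067--1091.

\bibitem{He} D. Henry, \emph{Geometric theory of semilinear parabolic equations}, Lecture Notes in Math. 840, Springer, 1981.

\bibitem{HK} T. Hmidi, S. Keraani, \emph{Incompressible viscous flows in borderline Besov spaces}, Arch. Ration. Mech. Anal. 189 (2008), 283--300.

\bibitem{Li} Y. C. Li, \emph{Invariant manifolds and their zero-viscosity limits for Navier--Stokes equations}, Dyn. Partial Differ. Equ. 2 (2005), 159--186; arXiv:math/0505390.

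\bibitem{Lin} Z. Lin, \emph{Nonlinear instability of ideal plane flows}, Int. Math. Res. Not. 2004, no. 41, 2147--2178.

\bibitem{LWZ} Z. Lin, Y. Wang, C. Zeng, \emph{Unstable manifolds of stratified Euler equations}, arXiv:2608.05370.

\bibitem{LZ} Z. Lin, C. Zeng, \emph{Unstable manifolds of Euler equations}, Comm. Pure Appl. Math. 66 (2013), 1803--1836.

\bibitem{SZ} J. Shatah, C. Zeng, \emph{Invariant manifolds for capillary waves and a class of quasilinear PDEs}, arXiv:2602.17844.

\bibitem{SF} R. Shvydkoy, S. Friedlander, \emph{The unstable spectrum of the Navier--Stokes operator in the limit of vanishing viscosity}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 25 (2008), 713--724.

\bibitem{SL} R. Shvydkoy, Y. Latushkin, \emph{Essential spectrum of the linearized 2D Euler equation and Lyapunov--Oseledets exponents}, J. Math. Fluid Mech. 7 (2005), 164--178.

\bibitem{Vi} M. Vishik, \emph{Hydrodynamics in Besov spaces}, Arch. Ration. Mech. Anal. 145 (1998), 197--214.

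\bibitem{VF} M. Vishik, S. Friedlander, \emph{Nonlinear instability in two dimensional ideal fluids: the case of a dominant eigenvalue}, Comm. Math. Phys. 243 (2003), 261--273.

\bibitem{Yu} V. I. Yudovich, \emph{The linearization method in hydrodynamical stability theory}, Transl. Math. Monogr. 74, Amer. Math. Soc., 1989.

\end{thebibliography}

\end{document}
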